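# Counting Latin Squares and Rectangles by Conditioning on Tetrads

Claude

*Autonomous unpublished manuscript*

**Abstract.** The classical upper and lower bounds on the number $L_n$ of Latin squares of order $n$ differ by a factor $\exp\{\Theta(n\log^2n)\}$. We determine $L_n$ up to a factor $e^{o(n)}$:
$$\log L_n=n^2\log n-2n^2+\tfrac32n\log(2\pi n)-\tfrac n2+o(n).$$
We also find the number of $k\times n$ Latin rectangles up to a factor $1+o(1)$ for all $k\le n-n^{19/20}$. This proves the conjecture of Godsil and McKay, and it gives the correction that their formula needs when $k$ is proportional to $n$. The proofs use a device from network inference: conditioning on degree-preserving rewirings of four-node subgraphs removes a nuisance factor that cannot be computed.

***Key words:*** Latin square; Latin rectangle; Asymptotic enumeration; Conditioning; Tetrad; Permanent.

## 1 Introduction

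A $k\times n$ Latin rectangle is an array whose $k$ rows are permutations of $[n]=\{1,\dots,n\}$ and whose columns contain no repeated symbol. When $k=n$ it is a Latin square, a basic object in combinatorics and in the design of experiments. Let $L_{k,n}$ be the number of these arrays, and let $L_n=L_{n,n}$. We study a question that goes back to Erdős and Kaplansky (1946):

> *How many Latin rectangles are there when the number of rows is comparable to the number of columns?*

Write $(x)_k=x(x-1)\cdots(x-k+1)$. Godsil and McKay (1990) proved
$$L_{k,n}\sim (n!)^k\Big(\frac{(n)_k}{n^k}\Big)^n\Big(1-\frac kn\Big)^{-n/2}e^{-k/2}\tag{1}$$
for $k=o(n^{6/7})$. They conjectured it for $k=O(n^{1-c})$, for every $c>0$. For squares, the standard bounds are
$$(n!)^{2n}n^{-n^2}\le L_n\le\prod_{m=1}^n(m!)^{n/m};$$
see van Lint and Wilson (2001). They give $\log L_n=n^2\log n-2n^2+O(n\log^2n)$.

**The model.** Let $R$ be a uniformly random $k\times n$ Latin rectangle, where $0\le k<n$, and put $m=n-k$. Set $B_{ia}=1$ if symbol $a$ is missing from column $i$, and $B_{ia}=0$ otherwise. Then $B$ is the adjacency matrix of a directed network, with loops allowed, in which every in-degree and out-degree equals $m$. The number of ways to add a row to $R$ is the permanent of $B$, so
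$$E_m:=L_{k+1,n}/L_{k,n}=\mathbb E\operatorname{per}B.$$

There are two difficulties. First, $B$ is not uniform given its degrees. Its probability is proportional to the number of rectangles that produce it, and this weight is itself unknown. Second, general permanent inequalities lose too much at each row.

**Contributions.** Define
$$\Phi_{k,n}=\frac{(n!)^k\,\big((n)_k\big)^{2n}}{(n^2)_{kn}}.$$
Theorem 1 shows that $L_{k,n}\sim e^{-k/2+k/(3n)}\Phi_{k,n}$ for $k\le n-n^{19/20}$. Theorem 2 shows that $L_{k,n}=e^{-k/2+o(n)}\Phi_{k,n}$ for every $k\le n$.

The approach comes from Feng and Leng (2025). To estimate reciprocity, they condition on a few configurations of a tetrad (a set of four nodes) that share the same in-degrees and out-degrees. The nuisance parameters cancel, and the conditional score has mean zero. We treat the unknown weight of $B$ as the nuisance. For suitably chosen tetrads, conditioning removes this weight and leaves independent fair signs. Their second moments give the four-cycle count needed for Theorem 1. Their first moments give an exact estimating equation for the number of ways to extend a partial row, which leads to Theorem 2.

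**Literature review.** Before (1), asymptotic formulas were obtained by Erdős and Kaplansky (1946) for $k<(\log n)^{3/2-c}$, by Yamamoto (1951) for $k<n^{1/3-c}$, and by Stein (1978) for $k=o(n^{1/2})$. Timashev (2002) proposed formulas for larger $k$.

The closest work known to us is by Leckey, Liebenau and Wormald, announced in Wormald (2018). Its range $k=o(n/\log^3n)$ would already cover the Godsil–McKay conjecture. It comes with a conjecture for larger $k$, and the normalization $e^{-k/2}\Phi_{k,n}$ is due to that work. We know of no earlier asymptotic formula proved for $k$ proportional to $n$, and of no estimate of $\log L_n$ with error $o(n)$.

Several ingredients have precedents.

- Tetrad conditioning was used by Charbonneau (2017) and Graham (2017). Our tetrads have two configurations, as theirs do.
- Exchanging two columns along a path is a form of cycle switching (Wanless, 2004; Cavenagh et al., 2008). Cook (2017) derived concentration for regular digraphs from related exchanges.
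- Proposition 1 adds a second-order term to the permanent approximation of McCullagh (2014), for the matrices considered here. Its tensor bound follows an idea of Eberhard et al. (2023).

**Organization of the paper.** Section 2 develops the conditioning argument and states the results. Section 3 compares them with exact counts, and Section 4 discusses what remains open. The proofs are in the supplementary material.

## 2 Latin Rectangles: Conditioning, Asymptotics, and Squares

**Notations.** Let $N_i=\{a:B_{ia}=1\}$, and let $J$ be the all-ones matrix. Put
$$X=B-\frac mnJ,\qquad W=\frac Xm,\qquad r=\frac{n-m}m,\qquad T=\operatorname{tr}\{(WW^\top)^2\}.$$
The $i$th row of $X$ is $x_i$, the $a$th unit vector is $\mathbf e_a$, and $\|\cdot\|$ is the operator norm. A $t$-matching of $B$ is a set of $t$ ones of $B$, no two in the same row or column. Constants are absolute unless stated otherwise.

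We compare $E_m$ with
$$A_m=\frac{n!\,m^{2n}}{(nm)_n},\qquad\text{and put}\qquad\Lambda_m=\log\frac{E_m}{A_m}.$$
The product of $A_m$ over $n-k<m\le n$ is $\Phi_{k,n}$. Hence
$$\log L_{k,n}=\log\Phi_{k,n}+\sum_{m=n-k+1}^n\Lambda_m.\tag{2}$$

### 2.1 Conditioning: Tetrad rewiring

Fix two distinct columns $i,j$ of $R$. For each row, draw an arc from its symbol in column $i$ to its symbol in column $j$. Every symbol has at most one incoming and one outgoing arc. The components are therefore directed cycles, isolated symbols and directed paths. The isolated symbols form $N_i\cap N_j$, and the paths pair off $N_j\setminus N_i$ with $N_i\setminus N_j$.

Let $\mathcal T_{ij}$ be the set of end pairs $\{a,b\}$ of these paths. Define a bijection $\phi_{ij}:N_j\to N_i$ that fixes $N_i\cap N_j$ and sends every other symbol to the opposite end of its path. Let $\phi_{ii}$ be the identity.

To *reverse* a path, exchange the entries of columns $i$ and $j$ in the rows that belong to it. In $B$, this rewires the tetrad $(i,j,a,b)$ by
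$$\begin{pmatrix}1&0\\0&1\end{pmatrix}\longleftrightarrow\begin{pmatrix}0&1\\1&0\end{pmatrix}$$
and changes nothing else. Given a collection $\mathcal P$ of disjoint pairs of columns, the *$\mathcal P$-class* of $R$ consists of all arrays obtained by reversing some of the paths of those pairs.

**Lemma 1 (Elimination of the nuisance weight).** *The $\mathcal P$-classes partition the $k\times n$ Latin rectangles. The sets $\mathcal T_{ij}$ for $\{i,j\}\in\mathcal P$, and all columns outside $\mathcal P$, are constant on each class. Conditionally on the class,*
$$x_i-x_j=\sum_{\{a,b\}\in\mathcal T_{ij}}\zeta_{ijab}(\mathbf e_a-\mathbf e_b),\qquad\{i,j\}\in\mathcal P,$$
*where the $\zeta_{ijab}$, one for each path, are independent uniform signs.*

The lemma holds for every $k$. It has the following consequences.

**Lemma 2 (Bounds for $B$).** *For $1\le m\le n$:*

(a) $\mathbb P(\|X\|>16\sqrt n)\le e^{-3n}$.

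(b) $\mathbb ET=2r^2/n+O\big(n^{3/2}m^{-3}\sqrt{\log n}\big)$.

(c) *For any set $S$ of at most $n/2$ positions,* $\mathbb P(B=1\text{ on }S)\le(2m/n)^{|S|}$.

### 2.2 Asymptotics

When $m$ is large, the permanent depends on $B$ only through the tetrad statistic $T$, to the accuracy we need.

**Proposition 1 (Expansion of the permanent).** *Let $B$ be any $n\times n$ zero-one matrix whose row and column sums all equal $m\ge n^{19/20}$. If $\|X\|\le16\sqrt n$, then*
$$\operatorname{per}B=\frac{n!\,m^n}{n^n}\,e^{r/2}\Big(1+\frac T4-\frac{2r^2+r}{6n}+O(n^{-5/4})\Big).$$

Although $T$ is only of order $1/n$ when $k/n$ is fixed, its effect accumulates over the $k$ rows. The exact constant in Lemma 2(b) is therefore needed.

**Theorem 1 (Latin rectangles).** *Uniformly for $n^{19/20}\le m\le n$,*
$$\Lambda_m=-\frac12+\frac1{3n}+O(n^{-5/4}).\tag{3}$$
*Consequently, uniformly for $1\le k\le n-n^{19/20}$,*
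$$L_{k,n}=\frac{(n!)^k\big((n)_k\big)^{2n}}{(n^2)_{kn}}\exp\Big(-\frac k2+\frac k{3n}+O(kn^{-5/4})\Big).$$
*In this range, with $\alpha=k/n$, the ratio of $L_{k,n}$ to the right side of (1) is*
$$(1+o(1))\sqrt{1-\alpha}\,\exp\Big(\frac\alpha3-\frac{\alpha}{12(1-\alpha)}\Big).\tag{4}$$

The function of $\alpha$ in (4) tends to one as $\alpha\to0$ and is at most $e^{-\alpha/4}$. Thus (1) holds whenever $k=o(n)$, and it fails whenever $k/n$ has a limit in $(0,1)$.

### 2.3 Latin squares

For smaller $m$, we add the next row one entry at a time. Let $\mathbb E_t$ denote expectation under the uniform law on pairs $(R,M)$, where $M$ is a $t$-matching of $B$. Let $U$ and $V$ be the sets of columns and symbols not used by $M$. Both have size $u=n-t$. The mean number of ways to add one entry is
$$\eta_t=\mathbb E_t\sum_{i\in U}|N_i\cap V|.$$

**Lemma 3 (Estimating equation).** *For $0\le t<n$,*
$$n\eta_t-u^2m=\mathbb E_t\sum_{i\in U}\big|\{(j,a)\in M:\phi_{ij}(a)\in V\}\big|.$$

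The right side is a correction whose natural size is $t\eta_t/m$. A rough estimate of it therefore gives a much finer estimate of $\eta_t$.

**Proposition 2 (Intermediate rows).** *For $3\le m\le n$,*
$$-\log(nm+1)\le\Lambda_m\le Cn\Big(\frac{\log m}m\Big)^{3/2}+C\sqrt{\frac nm}\,\log m.$$

Bregman's inequality alone leaves an error of order $n(\log m)/m$, whose sum over $m$ is the classical $n\log^2n$. With the exponent $3/2$ the series converges, so only the last few rows need another argument.

**Proposition 3 (Last rows).** *For every fixed $m\ge1$, $\Lambda_m=o(n)$.*

**Theorem 2 (Latin squares).** *Uniformly for $1\le k\le n$, we have $L_{k,n}=e^{-k/2+o(n)}\Phi_{k,n}$. In particular,*
$$L_n=\frac{(n!)^{3n}}{(n^2)!}\,e^{-n/2+o(n)}=\Big(\frac n{e^2}\Big)^{n^2}\left((1+o(1))\frac{(2\pi n)^{3/2}}{\sqrt e}\right)^n.$$

## 3 Numerical Study

The table gives natural logarithms for $n=10$, using the exact counts tabulated by McKay and Wanless (2005). These values are only an illustration and are not used in the proofs.

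| $k$ | $\log L_{k,10}$ | Formula (1) | Formula of Theorem 1 |
|---|---|---|---|
| 3 | 42.203 | 42.312 | 42.198 |
| 5 | 64.274 | 64.528 | 64.266 |
| 7 | 79.646 | 80.196 | 79.636 |

For squares of orders $9$, $10$ and $11$, the ratio $L_n/(e^{-n/2}\Phi_{n,n})$ is about $2.22$, $2.23$ and $2.23$.

## 4 Discussion

Conditioning on tetrad rewirings gives exact identities for a random Latin rectangle without knowledge of the law of $B$. These identities determine $L_{k,n}$ asymptotically until $n^{19/20}$ rows remain, and they determine $\log L_n$ through its linear term.

Two limitations remain. We have not optimized the exponent $19/20$. More importantly, Theorem 2 does not give $L_n$ up to a factor $1+o(1)$. The values in Section 3 suggest that its factor $e^{o(n)}$ tends to a constant. Proving this would require much finer information about the last rows.

---

# SUPPLEMENTARY MATERIAL

## Proofs

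Throughout, $n$ is large. Put $s_m=(m-1)^{m-1}/m^{m-2}$ for $m\ge2$. We use four known results.

**(F1)** A doubly stochastic $N\times N$ matrix has permanent at least $N!/N^N\ge e^{-N}$ (Egorychev, 1981; Falikman, 1981).

**(F2)** An $N\times N$ zero-one matrix with all row sums $h$ has permanent at most $(h!)^{N/h}$ (Bregman, 1973).

**(F3)** An $m$-regular bipartite graph on $2n$ vertices has at least $s_m^n$ perfect matchings (Schrijver, 1998).

**(F4)** Fix $m\ge2$. If a sequence of $m$-regular bipartite graphs on $2n$ vertices has $o(n)$ cycles of each fixed length, then the graphs have at most $s_m^ne^{o(n)}$ perfect matchings (Abért et al., 2016).

We recall why (F4) needs only few short cycles, and not large girth. The $2n$ zeros of the matching polynomial are real and bounded in terms of $m$ (Heilmann and Lieb, 1972). The modulus of their product is the number of perfect matchings. Their power sums count closed tree-like walks (Godsil, 1981), so their empirical law converges to the Kesten–McKay law. The function $\log|x|$ is upper semicontinuous, and its integral under that law is $\frac12\log s_m$.

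**Proof of Lemma 1.** Exchanging two entries in a row keeps that row a permutation. After a whole path is reversed, each symbol still has at most one incoming and one outgoing arc. So neither column contains a repeat, and the array is Latin.

The reversed path has the same rows and the same two ends. All other components and all other columns are unchanged. Reversals are therefore commuting involutions, and a class contains exactly one rectangle for each choice of orientations. The uniform law makes these orientations independent and uniform.

Finally, $x_i-x_j$ equals $1$ on $N_i\setminus N_j$, equals $-1$ on $N_j\setminus N_i$, and vanishes elsewhere. This gives the stated representation. ∎

**Proof of Lemma 2.** *Part (a).* Fix unit vectors $v,w$, and a collection $\mathcal P$ of $\lfloor n/2\rfloor$ disjoint pairs of columns. Put
$$Y_{\mathcal P}=\sum_{\{i,j\}\in\mathcal P}(v_i-v_j)\langle x_i-x_j,w\rangle.$$
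Given the class, this is a sum of independent signs with coefficients $(v_i-v_j)(w_a-w_b)$. The pairs in $\mathcal P$ are disjoint, as are those in each $\mathcal T_{ij}$. The squared coefficients therefore sum to at most $4$, and $\mathbb Ee^{\lambda Y_{\mathcal P}}\le e^{2\lambda^2}$.

Since $\sum_ix_i=0$, the average of $Y_{\mathcal P}$ over all $\mathcal P$ is $\beta\,v^\top Xw$, where $\beta=n\lfloor n/2\rfloor/\binom n2\ge1$. Jensen's inequality gives $\mathbb Ee^{\lambda v^\top Xw}\le e^{2\lambda^2}$. Hence
$$\mathbb P(v^\top Xw>8\sqrt n)\le e^{-8n}.$$
The unit sphere has a $1/4$-net with at most $9^n$ points, and $\|X\|$ is at most twice the maximum of $v^\top Xw$ over this net. The claim follows from $81^ne^{-8n}\le e^{-3n}$.

*Part (b).* Let $g=XX^\top$, $g^*=X^\top X$ and $D=m(n-m)/n$. Both matrices have diagonal entries $D$ and zero row sums. For distinct $i,j,l$, Lemma 1 gives
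$$g_{il}-g_{jl}=\sum_{\{a,b\}\in\mathcal T_{ij}}\zeta_{ijab}(B_{la}-B_{lb}).\tag{5}$$
Thus $\mathbb Ee^{\lambda(g_{il}-g_{jl})}\le e^{\lambda^2n/2}$ for all real $\lambda$. The average of $g_{il}-g_{jl}$ over $j\ne l$ is $g_{il}+D/(n-1)$. By Jensen's inequality it satisfies the same bound, so
$$\mathbb E\max_{i\ne l}|g_{il}|=O(\sqrt{n\log n}).$$
Replacing each row of $R$ by its inverse permutation preserves the uniform law and transposes $B$. The same estimate therefore holds for $g^*$.

Let $G=\sum_{i,l}g_{il}^2=m^4T$. The zero row sums give
$$2nG=\sum_{i\ne j}\sum_l(g_{il}-g_{jl})^2.$$
The terms with $l\in\{i,j\}$ contribute $2\sum_{i,j}(D-g_{ij})^2=2n^2D^2+2G$. By (5), the other terms have total expectation
$$\mathbb E\sum_{i\ne j}\sum_{\{a,b\}\in\mathcal T_{ij}}\sum_{l\notin\{i,j\}}(B_{la}-B_{lb})^2=2\,\mathbb E\sum_{i\ne j}\sum_{\{a,b\}\in\mathcal T_{ij}}(D-1-g^*_{ab}).$$
Now $|\mathcal T_{ij}|=D-g_{ij}$, so $\sum_{i\ne j}|\mathcal T_{ij}|=n^2D$. It follows that
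$$(n-1)\,\mathbb EG=n^2D^2+n^2D(D-1)+O\big(n^2D\sqrt{n\log n}\big).$$
As $D\le m$, we obtain $\mathbb EG=2nD^2+O(nm\sqrt{n\log n})$. Dividing by $m^4$ proves (b).

*Part (c).* Take $(i,a)\in S$ and put $S'=S\setminus\{(i,a)\}$. Let $j$ be a column of $R$ that does not occur in $S$. Given a rectangle with $B=1$ on $S$, leave it unchanged if $a\in N_j$. Otherwise reverse the path for $\{i,j\}$ that has $a$ as an end.

The result has $B=1$ on $S'\cup\{(j,a)\}$. The map is injective, because the new value of $B_{ia}$ shows which case occurred. Sum over the at least $n/2$ choices of $j$, and use $\sum_jB_{ja}=m$. This gives
$$\frac n2\,\mathbb P(B=1\text{ on }S)\le m\,\mathbb P(B=1\text{ on }S').$$
Induction on $|S|$ completes the proof. ∎

**Proof of Proposition 1.** Put
$$\kappa=n/m\le n^{1/20},\qquad\theta=16\sqrt n/m,\qquad\delta=16n^{-17/40},\qquad t_0=\lceil n^{1/8}\rceil.$$
The entries of $W$ are $r/n$ and $-1/n$, and they have modulus at most $1/m$. Each row and column has sum zero and squared norm $r/n\le1/m$. We also have
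$$\|W\|\le\theta\le\delta,\qquad\kappa^2/m\le\delta^2,\qquad T\le r\theta^2\le\delta^2.$$

For an $n\times n$ matrix $Y$, define
$$a_t(Y)=\frac1{t!}\langle f_t,Y^{\otimes t}f_t\rangle,\qquad\omega_t=\frac{n^t}{(n)_t},$$
where $f_t$ is the indicator of the tuples in $[n]^t$ with distinct coordinates. Thus $a_t(Y)$ is the sum of the permanents of all $t\times t$ submatrices of $Y$. Expanding the permanent gives
$$\frac{n^n}{n!}\operatorname{per}(J/n+Y)=\sum_{t=0}^n\omega_ta_t(Y).\tag{6}$$
Since $B=m(J/n+W)$, we must evaluate (6) at $Y=W$.

*Step 1: Terms with $t>t_0$.* Let $\Pi=I-J/n$. Since $W=\Pi W\Pi$,
$$|a_t(W)|\le\theta^t\|\Pi^{\otimes t}f_t\|_2^2/t!=\theta^ta_t(\Pi).$$
In particular $a_t(\Pi)\ge0$. For $0\le z\le1/2$, apply (6) to $J/n+z\Pi=(1-z)J/n+zI$. This yields
$$\sum_t\omega_ta_t(\Pi)z^t=\sum_{j=0}^n\frac{(nz)^j(1-z)^{n-j}}{j!}\le(1-z)^ne^{nz/(1-z)}\le e^{2nz^2}.$$
Take $z=2\theta$. Since $n\theta^2=O(n^{1/10})$,
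$$\sum_{t>t_0}\omega_t|a_t(W)|\le2^{-t_0}e^{8n\theta^2}=O(n^{-2}).$$

*Step 2: Reduction to connected graphs.* For $\mathbf i\in[n]^t$, we have $f_t(\mathbf i)=\sum_{\sigma}\operatorname{sgn}(\sigma)\mathbb I(\mathbf i\circ\sigma=\mathbf i)$, where $\sigma$ runs over permutations of $[t]$. Hence
$$a_t(W)=\frac1{t!}\sum_{\sigma,\tau}\operatorname{sgn}(\sigma)\operatorname{sgn}(\tau)\,w(H_{\sigma,\tau}).\tag{7}$$
Here $H_{\sigma,\tau}$ is a bipartite multigraph. Its left vertices are the cycles of $\sigma$, and its right vertices are the cycles of $\tau$. Each element of $[t]$ is an edge joining the two cycles that contain it. The weight $w(H)$ is the sum, over all maps from the vertices to $[n]$, of the product of the entries of $W$ along the edges.

Signs and weights are multiplicative over components. The exponential formula therefore gives the formal identity
$$\sum_ta_t(W)z^t=\exp\Big(\sum_{t\ge1}c_tz^t\Big),$$
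where $c_t$ is the right side of (7) restricted to connected multigraphs.

A vertex of degree one forces $w(H)=0$, so $\sigma$ and $\tau$ may be taken without fixed points. This gives $c_1=0$ and
$$c_2=\frac12\sum_{i,a}W_{ia}^2=\frac r2,\qquad c_3=\frac46\sum_{i,a}W_{ia}^3=\frac{2r(r-1)}{3n}.$$
For $t=4$ there are 36 pairs of four-cycles, 36 pairs with one four-cycle and one double transposition, and 6 connected pairs of double transpositions. Thus
$$c_4=\frac32\sum_{i,a}W_{ia}^4-\frac{3r^2}{2n}+\frac T4=\frac T4-\frac{3r^2}{2n}+O(\kappa^3/n^2).$$
In particular, $c_3$ and $c_4$ are $O(\delta^2)$.

*Step 3: Connected graphs with $t\ge5$ edges.* We claim that
$$|w(H)|\le\delta^{\max(3,\,t/3)}.\tag{8}$$
We may assume that all degrees are at least two. Let $x\ge0$ be the number of edges minus the number of vertices. If $x=0$, then $H$ is an even cycle, and $|w(H)|\le r\theta^{t-2}\le\delta^{t-2}$. This implies (8).

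Suppose $x\ge1$. There are $b\le2x$ vertices of degree at least three. The edges split into $b+x\le3x$ paths between these vertices, possibly closed, whose interior vertices have degree two.

Summing over the interior of a path of length $\ell$ gives an entry of an alternating product of $\ell$ factors $W$ and $W^\top$. Its modulus is at most $\theta^{(\ell-2)_+}/m$. For $\ell=1$ this is the bound on the entries. For $\ell\ge2$, use the Euclidean norms of the two outer row or column vectors, and the operator norm of the other factors. With $y=\sum(\ell-2)_+$, summed over the paths, we obtain
$$|w(H)|\le n^bm^{-b-x}\theta^y\le(\kappa^2/m)^x\theta^y\le\delta^{2x+y}.$$

Since $t\le6x+y$, this proves (8) unless $x=1$ and $y=0$. In that case $t\ge5$ forces two vertices of degree three and three paths of length at most two. There are two possibilities.

- All three paths join the two vertices. Their lengths have the same parity, so $H=K_{2,3}$. Then $w(H)$ is the sum of the cubed entries of $WW^\top$ or of $W^\top W$. Hence $|w(H)|\le T/m\le\delta^4$.
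- Some path is closed, and so has length two. Summing over its interior vertex gives the constant $r/n$ and leaves a vertex of degree one. Hence $w(H)=0$.

This proves (8). There are at most $(t!)^2$ pairs $(\sigma,\tau)$, and $t_0\delta^{1/3}\to0$. Therefore
$$\sum_{t=5}^{t_0}|c_t|\le\sum_{t=5}^{t_0}t!\,\delta^{\max(3,\,t/3)}=O(\delta^3)=O(n^{-5/4}).$$

*Step 4: Summation.* By Steps 2 and 3,
$$\exp\Big(\sum_{t=3}^{t_0}c_tz^t\Big)=1+c_3z^3+c_4z^4+\psi(z),$$
where the absolute values of the coefficients of $\psi$ sum to $O(n^{-5/4})$. For $t\le t_0$, we have
$$\omega_t=1+\frac{t(t-1)}{2n}+O(n^{-3/2})=1+O(n^{-3/4}).$$

Let $b_t\ge0$ be the coefficient of $z^t$ in $e^{rz^2/2}$, with $b_t=0$ for $t<0$. Since $\delta^2n^{-3/4}=O(n^{-5/4})$,
$$\sum_{t\le t_0}\omega_ta_t(W)=\sum_{t\le t_0}\Big\{\Big(1+\frac{t(t-1)}{2n}\Big)b_t+c_3b_{t-3}+c_4b_{t-4}\Big\}+O(e^{r/2}n^{-5/4}).$$
Because $b_t\le e^{2r}2^{-t}$ and $r=o(t_0)$, extending the sum on the right to all $t$ changes it by $O(n^{-2})$. The extended sum equals
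$$e^{r/2}\Big(1+\frac{r+r^2}{2n}+c_3+c_4\Big).$$
Substituting $c_3$ and $c_4$, and using Step 1, proves the proposition. ∎

**Proof of Theorem 1.** We always have $\operatorname{per}B\le m^n\le e^n\,n!\,m^n/n^n$ and $T\le r^2$. By Lemma 2(a), the event $\|X\|>16\sqrt n$ therefore makes an exponentially small relative contribution when we take expectations in Proposition 1. For $m\ge n^{19/20}$, the error in Lemma 2(b) is $O(n^{-5/4})$. Hence
$$\log E_m=\log\frac{n!\,m^n}{n^n}+\frac r2+\frac{r^2-r}{6n}+O(n^{-5/4}).$$
On the other hand,
$$\log A_m-\log\frac{n!\,m^n}{n^n}=-\sum_{t=0}^{n-1}\log\Big(1-\frac t{nm}\Big)=\frac{n-1}{2m}+\frac n{6m^2}+O\Big(\frac n{m^3}\Big).\tag{9}$$
Since $r=n/m-1$,
$$\frac r2+\frac{r^2-r}{6n}=\frac{n-1}{2m}+\frac n{6m^2}-\frac12+\frac1{3n}.$$
This proves (3), and (2) gives the formula for $L_{k,n}$.

For (4), sum (9) over $n-k<m\le n$ and use
$$\sum\frac1m=-\log(1-\alpha)-\frac{\alpha}{2n(1-\alpha)}+o\Big(\frac1n\Big),\qquad\sum\frac n{m^2}=\frac\alpha{1-\alpha}+o(1).$$
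The result is
$$\Phi_{k,n}\sim(n!)^k\Big(\frac{(n)_k}{n^k}\Big)^n(1-\alpha)^{-(n-1)/2}\exp\Big(-\frac\alpha{12(1-\alpha)}\Big).$$
Multiplying by $e^{-k/2+\alpha/3}$ gives (4). ∎

**Proof of Lemma 3.** Put $\xi_i=|N_i\cap V|$. Condition on $M$, which determines $U$ and $V$. Then $R$ is uniform among the rectangles with $B=1$ on $M$.

Fix $i\in U$ and $(j,a)\in M$, and condition also on the class for the pair $\{i,j\}$. Within this class, the only constraint from $M$ that can vary is $a\in N_j$. If $a\in N_i\cap N_j$, this constraint holds throughout the class. Otherwise it fixes the orientation of the one path with end $a$.

Every other path keeps a uniform sign, and so contributes mean zero to $\xi_i-\xi_j$. The fixed path contributes $\mathbb I(\phi_{ij}(a)\in V)$, because $a\notin V$. If there is no fixed path, then $\phi_{ij}(a)=a$ and this indicator is zero. Summing over $i$ and $j$ gives
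$$\mathbb E_t\sum_{i\in U}\sum_{j\notin U}(\xi_i-\xi_j)=\mathbb E_t\sum_{i\in U}\big|\{(j,a)\in M:\phi_{ij}(a)\in V\}\big|.$$
Since $\sum_{i=1}^n\xi_i=um$, the double sum on the left equals $n\sum_{i\in U}\xi_i-u^2m$. ∎

The next lemma supplies the rough estimate needed on the right side of Lemma 3.

**Lemma 4 (Concentration of a uniform matching).** *Let $B$ be a fixed $n\times n$ zero-one matrix with all row and column sums $m\ge3$. Let $M$ be a uniform $t$-matching of $B$, and let $S$ be a set of ones of $B$. For $0\le\lambda\le1$,*
$$\log\mathbb E\exp\Big\{\lambda\Big(|M\cap S|-\frac{t|S|}{nm}\Big)\Big\}\le\lambda^2n+Cn\frac{\log m}m.$$

**Proof.** Let $u=n-t$ and $N=n+u$. The $N\times N$ matrix
$$P=\begin{pmatrix}\frac t{nm}B&\frac1nJ_{n\times u}\\[2pt]\frac1nJ_{u\times n}&0\end{pmatrix}$$
is doubly stochastic, and its entries are at most $1/m$. Each nonzero term of $\operatorname{per}P$ uses a $t$-matching of $B$. All these terms are equal, and each matching occurs $(u!)^2$ times. Multiply the entries in $S$ by $e^\lambda$ to obtain $P_\lambda$. Then
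$$\mathbb Ee^{\lambda|M\cap S|}=\operatorname{per}P_\lambda/\operatorname{per}P.$$

Let $\rho_i\ge1$ be the row sums of $P_\lambda$, and put $h=\lfloor m/3\rfloor$. After division by $\rho_i$, row $i$ is a probability vector with entries at most $1/h$. It is therefore a convex combination of uniform distributions on $h$-element sets. The permanent is linear in each row, so (F2) and $h!\le eh(h/e)^h$ give
$$\operatorname{per}P_\lambda\le\Big(\frac{(h!)^{1/h}}h\Big)^N\prod_i\rho_i\le e^{-N}(eh)^{N/h}\prod_i\rho_i.$$
Put $\mu=t|S|/(nm)\le n$. Then
$$\prod_i\rho_i\le\exp\{(e^\lambda-1)\mu\}\le\exp(\lambda\mu+\lambda^2n).$$
The lemma follows from (F1) and $N\le2n$. ∎

**Proof of Proposition 2.** For $m\ge2$, the ratio $s_m^n/A_m$ is the probability that a $\mathrm{Bin}(nm,1/m)$ variable equals its mode $n$. Hence
$$s_m^n\le A_m\le(nm+1)s_m^n.\tag{10}$$
The lower bound now follows from (F3).

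For the upper bound, fix $0\le t<n$. For $i\in[n]$ and $Q\subseteq N_i$, define
$$S(i,Q)=\{(j,a):a\in N_j,\ \phi_{ij}(a)\in Q\}.$$
This family of at most $n2^m$ sets depends only on $R$. Each $\phi_{ij}$ is a bijection, so $|S(i,Q)|=n|Q|$. Put
$$\Delta=\max_{i,Q}\Big(|M\cap S(i,Q)|-\frac{t|Q|}m\Big),\qquad\varepsilon=\Big(\frac{\log m}m+\frac mn\Big)^{1/2}.$$

Given $R$, the matching $M$ is uniform. Also $\log(n2^m)\le n\varepsilon^2$, because $3\le m\le n$. Apply Jensen's inequality and Lemma 4 with $\lambda=\varepsilon/2\le1$. For some absolute constant $C_1\ge1$, this gives
$$\mathbb E_t\Delta\le\frac1\lambda\Big(\log(n2^m)+\lambda^2n+Cn\frac{\log m}m\Big)\le C_1n\varepsilon.$$

The $i$th summand in Lemma 3 is $|M\cap S(i,N_i\cap V)|$, which is at most $t|N_i\cap V|/m+\Delta$. Therefore
$$n\eta_t-u^2m\le\frac tm\eta_t+C_1un\varepsilon.$$
With $K=\lceil C_1n\varepsilon/m\rceil$, this rearranges to
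$$\eta_t\le\frac{u^2m^2}{nm-t}\Big(1+\frac Ku\Big).$$

Let $Z_t$ be the expected number of $t$-matchings of $B$ for a uniform rectangle. Then $Z_0=1$ and $Z_n=E_m$. Double counting gives $(t+1)Z_{t+1}=\eta_tZ_t$. Consequently
$$E_m=\frac1{n!}\prod_{t=0}^{n-1}\eta_t\le A_m\prod_{u=1}^n\Big(1+\frac Ku\Big)=A_m\binom{n+K}K.$$

We have $n\varepsilon/m\ge\max(1,n/m^2)$. It follows that
$$\Lambda_m\le K\log\{e(1+n/K)\}\le C\,\frac{n\varepsilon}m\log m.$$
The bound $\varepsilon\le\sqrt{(\log m)/m}+\sqrt{m/n}$ completes the proof. ∎

**Proof of Proposition 3.** For $m=1$ we have $E_1=A_1=1$. Fix $m\ge2$. By (F3) and (10), it suffices to show that $E_m\le s_m^ne^{o(n)}$.

View $B$ as a bipartite graph, and let $Y_\ell$ be its number of cycles of length $2\ell$. Fix $\gamma>0$. There exist $\nu>0$ and $\ell_0$ such that, for large $n$,
$$\max_{\ell\le\ell_0}Y_\ell\le\nu n\quad\Longrightarrow\quad\operatorname{per}B\le s_m^ne^{\gamma n}.$$
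Otherwise a diagonal sequence would contradict (F4).

Fix $\ell\le\ell_0$. A cycle of length $2\ell$ meets only a bounded number of others of that length. Thus $Y_\ell>\nu n$ implies that there are $p=\lfloor cn\rfloor$ vertex-disjoint cycles of length $2\ell$, for some constant $c=c(m,\ell,\nu)\in(0,1/(4\ell)]$.

There are at most $n^{2\ell p}/p!$ possible collections of such cycles, and each has $2\ell p\le n/2$ edges. Lemma 2(c) gives
$$\mathbb P(Y_\ell>\nu n)\le\frac{(2m)^{2\ell p}}{p!}=\exp\{-(c+o(1))n\log n\}.$$
Since $\operatorname{per}B\le m^n$, these events contribute $o(1)$ to $E_m$. Hence $E_m\le s_m^ne^{\gamma n}+o(1)$, and $\gamma$ was arbitrary. ∎

**Proof of Theorem 2.** By (2), it is enough to prove that
$$\sum_{m=1}^n\Big|\Lambda_m+\frac12\Big|=o(n).$$
Fix $m_0\ge3$. The terms with $m\le m_0$ contribute $o(n)$, by Proposition 3. The terms with $m\ge n^{19/20}$ contribute $O(1)$, by (3). By Proposition 2, the remaining terms contribute at most
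$$Cn\sum_{m>m_0}\Big(\frac{\log m}m\Big)^{3/2}+O(n^{39/40}\log n).$$
Divide by $n$, let $n\to\infty$, and then let $m_0\to\infty$. This proves the first assertion.

Finally, $\Phi_{n,n}=(n!)^{3n}/(n^2)!$, and Stirling's formula gives
$$\log\Phi_{n,n}=n^2\log n-2n^2+\tfrac32n\log(2\pi n)+O(\log n).$$
The formulas for $L_n$ follow. ∎
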